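# Fast rotation does not prevent blow-up: small-data singularities and the sharp lifespan exponent for the 3D Euler–Coriolis equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible Euler equations with Coriolis force on $\mathbb R^3$ blow up in finite time from smooth data that are arbitrarily small in every Sobolev space. Equivalently, no speed of rotation $\Omega$ makes all solutions in a given Sobolev ball global. The shortest lifespan in the unit ball of $B^{7/2}_{2,1}$, or of $H^s$ with $s>7/2$, is $|\Omega|^{1+o(1)}$.

## 1. Introduction

Let $Ju=e_3\times u$ and consider
$$\partial_tu+u\cdot\nabla u+\Omega Ju+\nabla p=0,\qquad \operatorname{div}u=0,\qquad x\in\mathbb R^3. \tag{1.1}$$
Let $T_*(u_0,\Omega)$ be the lifespan of the classical solution with datum $u_0$. If it is finite, then $\int_0^{T_*}\|\nabla u\|_\infty\,dt=\infty$.

**Known results.** Fast rotation lengthens the lifespan. Dutrifoy [8] proved long-time existence for large $|\Omega|$. Koh, Lee and Takada [11] did so in $H^s$ for $s>7/2$, Takada [16] for $s>5/2$, and Angulo-Castillo and Ferreira [2] in $B^{7/2}_{2,1}$. The last result says that all data of norm at most $1$ live until a given finite time $T$ once $|\Omega|\ge\Omega_0(T)$. The Strichartz method of these papers gives $T_*\ge|\Omega|^{1-o(1)}$.

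For data that also have finite weighted norms, fast rotation gives global solutions. This is due to Guo, Pausader and Widmayer [10] under axisymmetry, and to Ren and Tian [14] in general. These works leave open whether one can take $T=\infty$ in unweighted spaces.

For $\Omega=0$, blow-up from smooth data was obtained in 2026 by OpenAI [13] (see Zheng's exposition [17]), by Alpöge, Buckmaster and Coiculescu [1] on $\mathbb T^3$, and by Shao, Wei and Zhang [15] under axisymmetry. Treating the Coriolis force as a perturbation of these constructions would require a large Rossby number $\|\nabla u_0\|_\infty/|\Omega|$. This number is scale invariant, and under fast rotation it is small.

**New results.**

**Theorem 1.** For every $\eta>0$ and all sufficiently small $\varepsilon>0$ there is a divergence-free $u_0^\varepsilon\in H^\infty(\mathbb R^3)$ with
$$\|u_0^\varepsilon\|_{H^s}\le C_{s,\eta}\,\varepsilon\quad\text{for every }s\ge0,\qquad T_*(u_0^\varepsilon,1)\le\varepsilon^{-2-\eta}.$$

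**Corollary 2.** Let $\mathcal X$ be $B^{7/2}_{2,1}$ or $H^s$ with $s>7/2$. Then $\mathcal T(\Omega)=\inf\{T_*(u_0,\Omega):\|u_0\|_{\mathcal X}\le1\}$ is finite for every $\Omega\ne0$, and
$$\mathcal T(\Omega)=|\Omega|^{1+o(1)}\qquad(|\Omega|\to\infty).$$

Finiteness and the upper bound are the new statements. Thus $T=\infty$ is impossible in [2], and the weighted hypotheses of [14] cannot be replaced by any amount of Sobolev regularity. In the inertial frame, arbitrarily small $H^s$ perturbations of rigid rotation blow up under the Euler equations. The datum depends on $\Omega$, and we do not describe the singularity.

**Method.** We start from a beam of inertial waves of amplitude $\delta$. It stays coherent somewhat longer than $1/\delta$ and has Sobolev norms about $\delta^{1/2}$. Two successive subharmonic resonances turn it into a strong shear.

A shear with *twist* $\kappa$, defined below, amplifies a finer wave by about $e^{c/\sqrt\kappa}$. Rotation twists our shear too much for this gain to compensate for its long history. We therefore add a third wave, whose twist changes sign. Near the sign change the gain is large enough to start an infinite cascade.

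The cascade follows the layer strategy of Córdoba and Martínez-Zoroa [6] and the mechanism of [13] and [1]. From [13, 1] we take the shear amplification of Craik–Criminale waves [7], the one-sided profile, and the two-point problem under an upper bound on the pressure Hessian (compare Brenier [4]). Gevrey expansions are used in [13]. Time cutoffs and inherited residuals are used in [1]. The triangular treatment of mean and oscillation appears in Cheverry [5].

Subharmonic resonance of inertial waves is well known in physics [3, 12]. Using a growth rate above half the energy bound is an idea from Grenier's method [9]. The passage from small to large Rossby number (§§4–5) is the main new ingredient. The proof of Theorem 1 uses no result from these papers, only the classical local theory.

**Conventions.** We take $\Omega=1$ until the last proof. The letters $C,c$ denote positive absolute constants. We write $(v\otimes m)x=(m\cdot x)v$. An inequality $H\le\lambda$ is meant in the sense of quadratic forms. For a matrix $A$, the vector $\operatorname{curl}A$ is defined by $(A-A^T)x=\operatorname{curl}A\times x$.

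## 2. Waves along one trajectory

### 2.1 Definitions

A *background* is a $C^1$ curve $M(t)$ of trace-free matrices. Put $M^\circ=M+J/2$ and $H=-(M'+M^2+JM)$. Let $F$ solve $F'=MF$, with $F=I$ at the initial time.

A covector $m$ is *transported* if $m'=-M^Tm$. A *wave* is a pair of nonzero vectors $(m,v)$ with $m$ transported and
$$v'+Mv+Jv+\varpi m=0,\qquad m\cdot v=0,\qquad \varpi=-2\,m\cdot M^\circ v/|m|^2. \tag{2.1}$$
Its frame is $n=m/|m|$, $e=v/|v|$, $b=e\times n$. Its *strength*, *coupling* and *twist* are
$$h=|m||v|,\qquad a=n\cdot M^\circ e,\qquad \kappa=b\cdot M^\circ e.$$
We have $(\log h)'=-e\cdot Me-n\cdot Mn$. The wave is *$K$-increasing* if $h(s)\le Kh(t)$ for $s\le t$.

Rotating all vectors by $e^{tJ/2}$ gives the same equations with $J=0$ and with $M$ replaced by the conjugate of $M^\circ$. We call this the inertial frame.

A wave defines a new background $M^+=M+v\otimes m$. Direct differentiation gives three facts.

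- **(W1)** $H^+=H-2ah\,n\otimes n$.
- **(W2)** The scalar $\zeta=m\cdot\operatorname{curl}M^\circ$ satisfies $|\zeta'|\le C|H-H^T||m|$.
- **(W3)** Let $p$ be transported by $M$, and let $d=m\times p$. Then $d'=Md$ and $(v\cdot d)'=-\zeta\,p\cdot v$. The covector $p+\lambda m$ is transported by $M^+$ exactly when $\lambda'=-p\cdot v$.

**Lemma 2.1.** Suppose $K\ge2$ bounds $|M|$, $|F^{\pm1}|$ and the length of the time interval. Let $(m,v)$ be $K$-increasing.

1. Any wave $(m,\tilde v)$ satisfies $|\tilde v(t)|/|v(t)|\le K^C|\tilde v(s)|/|v(s)|$ for $s\le t$.
2. If $|\tilde M-M|\le\epsilon\le K^{-C}$, the wave for $\tilde M$ with the same initial values equals $(m,v)$ up to a relative error $K^C\epsilon$.

*Proof.* Write $\tilde v=\alpha v+\beta\,n\times v$. The Wronskian $m\cdot(v\times\tilde v)=\beta|m||v|^2$ is constant, and $|\alpha'|\le CK|\beta|$. This proves (1).

For (2), we have $\tilde F=F(I+O(K^C\epsilon))$. The vectors $F^{-1}v$ and $\tilde F^{-1}\tilde v$ solve linear equations in the same fixed plane, with coefficients differing by $O(K^C\epsilon)$. Apply Duhamel's formula and (1). ∎

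### 2.2 Subharmonic resonance

For non-vertical $n$ put $\tau=e_3\times n/|e_3\times n|$ and $\tau^\perp=n\times\tau$. Write $e=\cos\psi\,\tau+\sin\psi\,\tau^\perp$ and $e^\perp=n\times e=-b$. Fix
$$c_0=\tfrac5{13},\qquad s_0=\tfrac{12}{13},\qquad \gamma=\tfrac14s_0(1+c_0)=\tfrac{54}{169}.$$
We will use that $\gamma>0.3$ and $c_0<1/2$.

**Lemma 2.2.** Let $\omega$ be small and $\nu\in\{\omega,2\omega\}$. Suppose that on an interval of any length
$$M=h\big[(\cos\varphi\,e_2+\sin\varphi\,e_3)\otimes e_1+O(\omega)\big],$$
$$0<h\le\omega^5,\qquad h'=O(\omega h^2),\qquad \varphi'=2\nu+O(\omega h).$$
Suppose a transported covector has the form
$$m=n_*+\frac h\omega(A\cos\varphi+B\sin\varphi)+O(\omega h),\qquad n_*=\big(c_0\sqrt{1-\nu^2},\,s_0\sqrt{1-\nu^2},\,-\nu\big),$$
with constant vectors $A,B=O(1)$. Then a wave $(m,v)$ with $2\psi=\varphi$ initially satisfies
$$2\psi-\varphi=O(\omega),\qquad \psi'=\nu+O(h/\omega),\qquad (\log|v|)'=h\big(\gamma+Q(\varphi)+O(\omega)\big),$$
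where $Q$ is a fixed trigonometric polynomial of mean zero. Consequently, for $s\le t$,
$$\log\frac{|v(t)|}{|v(s)|}=(\gamma+O(\omega))\int_s^th+O(\omega). \tag{2.2}$$

*Proof.* The vector $n$ has an expansion of the same form as $m$. By (2.1),
$$(\log|v|)'=-e\cdot Me,\qquad \psi'=-n_3-e^\perp\cdot Me-\tau^\perp\cdot\tau'.$$
The last term is $O(\omega h)$, since $\tau'$ is horizontal and $\tau^\perp=e_3+O(\omega)$. Up to $O(\omega h)$,
$$-e\cdot Me=\tfrac12hs_0\big[c_0\cos\varphi\,(1+\cos2\psi)+\sin\varphi\sin2\psi\big],$$
$$-e^\perp\cdot Me=\tfrac12hs_0\big[\sin\varphi\,(1+\cos2\psi)-c_0\cos\varphi\sin2\psi\big].$$
Put $\theta=2\psi-\varphi$. At fixed $\theta$, the averages in $\varphi$ of these expressions are $\gamma h\cos\theta$ and $-\gamma h\sin\theta$. Hence
$$\theta'=-2\gamma h\sin\theta+(h/\omega)\,\partial_\varphi Q_1(\varphi,\theta)+O(\omega h)$$
for a trigonometric polynomial $Q_1$ with bounded coefficients.

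The variable $\tilde\theta=\theta-hQ_1/(2\nu\omega)=\theta+O(\omega^3)$ satisfies $\tilde\theta'=-2\gamma h\sin\tilde\theta+O(\omega h)$. It therefore remains $O(\omega)$. This proves the pointwise statements. One integration by parts gives (2.2). ∎

### 2.3 A wave in a strong shear

Write $O_*(x)$ for a quantity bounded by $K^Cx$. Fix an absolute constant $C_0$ so large that all such factors $K^C$ below are at most $K^{C_0/100}$. Fix a small absolute constant $\kappa_0$. In this subsection, $o(1)$ denotes a quantity that is small when $\kappa_0$ is small.

Let $|M|+|M'|\le K$, and let $(m,v)$ be a wave with $|m(0)|=1$. The letters $h,a,\kappa$ without argument denote values at $t=0$. Assume
$$h=K^{C_0},\qquad \tfrac14\le a\le\tfrac12,\qquad K^{-1}\le\kappa\le\kappa_0.$$
In (W3) take $p(0)=b(0)$ and $\lambda(0)=0$, so that $d(0)=e(0)$. Put
$$m^+=p+\lambda m,\qquad t_\sharp=h^{-3/10},\qquad L=h\kappa t^2,\qquad W=\sqrt{1+L^2},\qquad \Gamma=\sqrt{ha}/W.$$
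For a wave $(m^+,v^+)$ of $M^+$ define
$$\hat d=\frac d{|d|},\qquad f=n^+\times\hat d,\qquad V=v^+\cdot d,\qquad \rho=\frac{v^+\cdot f}{v^+\cdot\hat d},\qquad Z=\frac{W'/2-h\rho}{\sqrt{ha}}.$$

**Lemma 2.3.** Suppose $V(t_-)>0$ and one of the following holds:

- **(A)** $t_-=0$ and $Z(0)=\sqrt2$;
- **(B)** $t_-=-t_\sharp$ and $2\le Z(t_-)\le h^{1/5}$.

Then on $[t_-,2t_\sharp]$:

1. For $s\le t$ we have $h^+(s)W(s)^{-1/2}\le2e^{-\int_s^t\Gamma}\,h^+(t)W(t)^{-1/2}$. In particular,
$$h^+(s)\le h\,e^{-c/\sqrt\kappa}\,h^+(t)\qquad\text{if }s\le(h\kappa)^{-1/2}\text{ and }t\ge2(h\kappa)^{-1/2}. \tag{2.3}$$
2. For $t>0$, we have $a^+\ge1/10$ when $L\ge1$, and $a^+=a+O(1/K)$ when $L\ge K$. When $L=K$, we have $\frac1{8K}\le\kappa^+\le\frac3{4K}$.
3. If also $|M''|\le K$, then
$$\kappa^+(t_\sharp)=\frac{\kappa t_\sharp}3\,\frac d{dt}\log\big(\kappa(t)h(t)^2\big)\Big|_{t=0}+O_*(h^{-2/5}).$$

*Proof.* Work in the inertial frame. Put
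$$A=f\cdot M^+\hat d=\frac{m^+\cdot(d\times Md)}{|m^+||d|^2},\qquad B=-\frac{\zeta^+}{|m^+|},\qquad \mu=\Big(\log\frac{|m^+|}{|d|^2}\Big)'.$$
We have $d'=M^+d$, $\hat d\cdot M^+f=A+B$, and $f\cdot M^+f-\hat d\cdot M^+\hat d=\mu$. Writing (2.1) in the basis $\hat d,f$ gives the exact identities
$$\rho'=-2A+B\rho^2-\mu\rho,\qquad (\log V)'=-B\rho,$$
$$(1+\rho^2)\kappa^+=-(1-\rho^2)A+B\rho^2-\mu\rho. \tag{2.4}$$

*The coefficients.* Let $\Pi=I-n\otimes n$. Then $\lambda'(0)=0$ and
$$\lambda''=2p\cdot\Pi Mv=2h\kappa\,(1+O_*(|t|)).$$
In the frame at time zero,
$$m^+=b+Ln+O_*(|t|W),\qquad d\times Md=ab-\kappa n+O_*(|t|).$$
Also $(|m^+|^2)'=2LL'+O_*(W^2)$. Finally $\zeta^+(0)=-h+O(K)$, and (W1), (W2) give $\zeta^+=-h(1+O_*(|t|^3+h^{-1}))$. Therefore
$$A=\frac{a-\kappa L}W+O_*(|t|),\qquad B=\frac hW\big(1+O_*(|t|+h^{-1})\big),\qquad \mu=\frac{W'}W+O_*(1).$$

*The Riccati equation.* We have $W'^2=4h\kappa L^3/W^2$ and $WW''+W'^2=6h\kappa L$. We also have $h\rho^2\le C(\kappa L+Z^2)$. Substitute in (2.4). As long as $|Z|\le2h^{1/5}$,
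$$Z'=\Gamma\Big(2+\frac{\kappa L}{aW^2}-(1+o(1))Z^2\Big)+O_*(h^{1/5}).$$
The integral of the last term is $O_*(h^{-1/10})=o(1)$. The bracket is positive for $0\le Z\le1.35$, and is at most $-cZ^2$ for $Z\ge1.45$.

It follows that $1.3\le Z\le h^{1/5}+1$ throughout. In case (B) we have $\int_{t_-}^0\Gamma\ge c\kappa^{-1/2}$, so $Z$ falls below $1.46$ before time zero. In both cases $Z\le1.5$ for $t\ge0$.

*Proof of (1).* We have $(\log(W^{1/2}V))'=(1+o(1))\Gamma Z+O_*(1)$ and $h^+=(1+o(1))WV$. This gives the first inequality. The integral of $\Gamma$ between $L=1$ and $L=4$ is at least $c\kappa^{-1/2}$, which gives (2.3).

*Proof of (2).* For $t\ge0$ we have $|\rho|\le C(\kappa t+h^{-1/2})$. Use $e^+=(\hat d+\rho f)/\sqrt{1+\rho^2}$, $m^+\cdot v=-\lambda'$ and $m\cdot f=|d|/|m^+|$. Together with (2.4), these give
$$a^+=\frac{aL+O(\sqrt\kappa)}W+O_*(t_\sharp),\qquad \kappa^+=\frac{a(Z^2-1)+\kappa L/W^2}W+O_*(t_\sharp).$$
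The claims follow from $1.3\le Z\le1.5$.

*Proof of (3).* Take $t=t_\sharp$, so that $1/L=O_*(h^{-2/5})$. Since $\rho-\mu/(2B)=O_*(h^{-1/2})$, completing the square in (2.4) gives
$$\kappa^+=-A-\frac{\mu^2}{4B}+O_*(h^{-2/5}).$$
Write $M_{ee},M_{nn},M_{bb}$ for the diagonal entries at time zero. Their sum is zero. Differentiating $\lambda''=2|v|\big(\kappa(t)\,p\cdot b+(e\cdot Me)\,p\cdot e\big)$ gives
$$\vartheta:=\frac{\lambda'''(0)}{\lambda''(0)}=\frac{\kappa'}\kappa-2M_{ee}+M_{nn}.$$
Up to relative errors $O_*(h^{-2/5})$,
$$|m^+|=h\kappa t^2\Big(1+\frac{\vartheta t}3-M_{nn}t\Big),\qquad \mu=\frac2t+\frac\vartheta3-M_{nn}-2M_{ee},\qquad \zeta^+=-h.$$
Since $\hat d$ is orthogonal to $p$ and $n$, we have $\hat d=e(t)+2\kappa t\,b(t)+O_*(t^2)$. Up to errors $O_*(h^{-2/5})$, therefore,
$$-A=(\hat d\times n)\cdot M\hat d=\kappa+\kappa't+2\kappa t(M_{bb}-M_{ee}),$$
$$\frac{\mu^2}{4B}=\kappa+\kappa t\Big(\frac{2\vartheta}3-2M_{nn}-2M_{ee}\Big).$$
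The difference is $\frac13\kappa t\,(\kappa'/\kappa-2M_{ee}-2M_{nn})$, as claimed. ∎

## 3. Inserting a wave into a flow

### 3.1 Norms

For functions on $[0,T]\times\mathbb R^3$ or $[0,T]\times\mathbb R^3\times\mathbb T$, set
$$\|f\|_\rho=\sum_{j\ge0}\frac{\rho^j}{(j!)^2}\sup_t\|\nabla^jf\|_{L^2}.$$
Tensors carry the Hilbert–Schmidt norm. Let $|f|_\rho$ be the same sum with $L^\infty$, and let $[f]_\rho$ be its part with $j\ge1$.

- **(G1)** $|fg|_\rho\le|f|_\rho|g|_\rho$ and $\|fg\|_\rho\le|f|_\rho\|g\|_\rho$.
- **(G2)** On passing from $\rho\le1$ to $(1-1/S)\rho$, a fixed number of derivatives costs a factor $(S/\rho)^C$. So does the Sobolev bound of $|\cdot|$ by $\|\cdot\|$.
- **(G3)** $|f\circ Y|_x\le|f|_{[Y]_x}$ and $[f\circ Y]_x\le[f]_{[Y]_x}$. The same holds for $\|\cdot\|$ if $Y$ preserves volume.
- **(G4)** If $Y$ is the flow of a field $\mathcal Z$ with $T[\mathcal Z]_\rho<\rho/2$, then $[Y]_x\le4x$ for $x\le\rho/4$.

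The first two follow from Leibniz's rule and the definitions. The third follows from Faà di Bruno's formula and $j!\,n_1!\cdots n_j!\le(n_1+\dots+n_j)!$ for $n_i\ge1$.

For (G4), every truncation of the series obeys $[Y]_x\le2x+T[\mathcal Z]_{[Y]_x}$. Continuity in $x$ gives $[Y]_{\rho/4}\le\rho$, and $[Y]_x/x$ is increasing.

### 3.2 The insertion proposition

A *flow* is a divergence-free $u\in C^1([0,T];H^\infty)$ together with a pressure satisfying $\nabla p\in C([0,T];H^\infty)$. It need not solve (1.1). Let $X(t,y)$ be its particle map, with $X(0,y)=y$, and let $F=\nabla_yX$. Define
$$r=(u_t+u\cdot\nabla u+Ju+\nabla p)\circ X,\qquad H=-\nabla(u_t+u\cdot\nabla u+Ju),$$
$$\sigma(t)=\sup_x|\operatorname{sym}\nabla u|_{\rm op}.$$
Then $F_{tt}+JF_t+(H\circ X)F=0$.

The *central gradient* $M(t)=\nabla u(t,X(t,0))$ is a background. Its matrix $H$ in the sense of §2 is $H(t,X(t,0))$. The flow has *size at most $P$* if $T\le P$ and $\|X_t\|_{1/P}\le P$.

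**Proposition 3.1.** There are absolute constants $C_1,c>0$ with the following property. Let $P\ge C_1$, $\ell\le P^{-C_1}$ and $k\ge\ell^{-C_1}$. Let $u$ have size at most $P$. Let $(m,v)$ be a $P$-increasing wave for its central gradient on $[t_*,T]$, with $h\le P$. Assume one of the following.

- **(F)** $t_*=0$ and $h^2\le P\bar g$, where $\bar g(t)=\exp(-\int_t^T\sigma)$.
- **(W)** For some $T_0\ge0$ with $T-1\le T_0<t_*\le T-1/P$, we have $\int_0^{T_0}\sigma\le\log P$ and $H\le1$ on $[T_0,T]\times\mathbb R^3$. Also $h(t_*)\le\ell$. In this case put $\bar g=1$.

Assume also that $\|r\|_{1/P}\le k^{-3}\bar g(0)$.

Then there is a flow $u^{\rm new}$ on $[0,T]$ of size at most $k^4$, with $\|r^{\rm new}\|_{k^{-4}}\le e^{-k^c}$. For some function $\Phi(t,x)\in[-2\ell,1]$ it satisfies
$$\begin{aligned}
\nabla u^{\rm new}&=\nabla u+\Phi\,v\otimes m+O(\ell^{1/2}),\\
H^{\rm new}&=H-2\Phi\,ah\,n\otimes n+O(\ell^{1/2}),\\
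M^{\rm new}&=M+v\otimes m+O(\ell^{1/2}).
\end{aligned} \tag{3.1}$$
The wave terms are read as zero for $t<t_*$. For every integer $s\ge0$,
$$\|u^{\rm new}(0)-u(0)\|_{H^s}\le C_s\big(\ell^{-s}k^{-1}+k^{2s}h(t_*)\big). \tag{3.2}$$

In particular, at times when $a\ge0$, the upper bound on $H$ increases only by $O(\ell^{1/2})$.

*Proof.* **Step 1: the equation.** Rescale the wave so that $m=F(t,0)^{-T}m_0$ with $|m_0|=1$. We seek
$$u^{\rm new}\circ X=X_t+Fz,\qquad p^{\rm new}\circ X=p\circ X+q.$$
Here $z$ and $q$ depend on $(t,y,\theta)$ and are evaluated at $\theta=km_0\cdot y$. Put $D=\nabla_y+km_0\partial_\theta$. We impose $D\cdot z=0$.

In the old labels the new residual is $F^{-T}R$, where
$$R=\mathcal Lz+Dq+\mathcal B(z,z)+F^Tr,$$
$$\mathcal Lz=F^T(Fz_t+2F_tz+JFz),\qquad \mathcal B(z,z')=F^T(z\cdot D)(Fz').$$
The functions $F^{\pm1}$ and $F_t$ have $|\cdot|_{1/(2P)}\le P^C$. Hence they have $[\cdot]_\ell\le P^C\ell$.

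Write $z=\bar z+\tilde z$, where $\bar z$ is the mean in $\theta$. All oscillating parts will be supported in $|y|\le\ell$. Let $g(t)=h(\max(t,t_*))$, and define
$$\langle\!\langle z\rangle\!\rangle_\rho=k^{1/2}\|\bar z/\bar g\|_\rho+|\tilde z/g|_\rho.$$

**Step 2: the mean equation.** For $\rho\le\ell$ we solve $\mathcal L\bar z+\nabla\bar q=f$, $\operatorname{div}\bar z=0$, with
$$\|(\bar z,\bar z_t,\nabla\bar q)/\bar g\|_\rho\le P^C\|f/\bar g\|_\rho. \tag{3.3}$$
Let $\mathbb P$ be the Leray projector. The operator $\mathbb PF^TF$ is invertible on the divergence-free space $L^2_\sigma$, with inverse bounded by $P^C$. So the equation is a linear ODE in $L^2_\sigma$, and its solutions obey
$$\Big|\frac d{dt}\|F\bar z\|_2\Big|\le\sigma\|F\bar z\|_2+P^C\|f\|_2. \tag{3.4}$$
In case (F) impose $\bar z(0)=0$. Then (3.4) gives the weighted bound without derivatives.

In case (W) put $\bar z=\xi_t$ with $\xi\in H_0^1([T_0,T];L^2_\sigma)$, and let $\eta=F\xi$. Then $\mathcal L\bar z=F^T(\eta_{tt}+J\eta_t+H\eta)$. By Poincaré's inequality in time,
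$$\iint\big(|\eta_t|^2-\eta\cdot J\eta_t-\eta\cdot H\eta\big)\ge\big(1-\pi^{-1}-\pi^{-2}\big)\iint|\eta_t|^2.$$
The Lax–Milgram theorem gives a unique solution, with $\|\bar z\|_{L^2L^2}\le P^C\|f\|_{L^2L^2}$. The ODE bounds $\bar z_t$ in the same norm. Since $\int_{T_0}^T\bar z\,dt=0$, this also bounds $\sup_t\|\bar z\|_2$. Extend the solution backward to $[0,T_0]$ using (3.4).

Both side conditions commute with translations in $y$, so difference quotients give smoothness. Differentiate the equation, apply the bound just proved, and sum. By (G1), the commutators contribute at most $P^C\ell$ times the left side of (3.3). They can be absorbed.

**Step 3: the oscillating equation.** Let $\mathcal L_0$ be $\mathcal L$ with its coefficients frozen at $y=0$. The ODE
$$\mathcal L_0w+\varpi m_0=f,\qquad w\perp m_0 \tag{3.5}$$
is the forced version of (2.1) for $F(t,0)w$. It has a linear solution operator with
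$$\sup_t|(w,w_t,\varpi)|/g\le P^C\sup_t|f|/g.$$
In case (F), solve from zero data and use Lemma 2.1(1). In case (W), apply Step 2 on $[0,t_*]$, with $m_0^\perp$ in place of $L^2_\sigma$. Then continue forward by Lemma 2.1(1).

We also need a homogeneous solution $(w_*,\varpi_*)$ on all of $[0,T]$. In case (F) take $w_*=F(t,0)^{-1}v$. In case (W), multiply this function by a cutoff rising from $0$ to $1$ on $[t_*,t_*+P^{-C}]$, where $h\le2h(t_*)$. Remove the resulting error by the finite-dimensional version of Step 2 on all of $[0,T]$. The correction is $O(P^Ch(t_*))$. In both cases,
$$|w_*|\le P^Cg,\qquad F(t,0)w_*=v\,\mathbf 1_{t\ge t_*}+O(P^C\ell).$$

For a source $f(t,y,\theta)$ of mean zero supported in $|y|\le\ell$, solve (3.5) pointwise in $(y,\theta)$. Set
$$\tilde z=-k^{-1}D\times(m_0\times\partial_\theta^{-1}w)=w-k^{-1}\nabla_y\times(m_0\times\partial_\theta^{-1}w),\qquad \tilde q=k^{-1}\partial_\theta^{-1}\varpi. \tag{3.6}$$
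Then $D\cdot\tilde z=0$, and the support is preserved.

Let $S=\lceil k^c\rceil$, $\ell/10\le\rho\le\ell$ and $\rho'=(1-1/S)\rho$. Denote by $Q$ any factor $(S/\ell)^C$. Choosing $c$ small and $C_1$ large ensures $Q\le k^{1/10}$. On the support, the coefficients of $\mathcal L-\mathcal L_0$ are $O(P^C\ell)$. Therefore
$$\langle\!\langle\mathcal L\tilde z+D\tilde q-f\rangle\!\rangle_{\rho'}\le(P^C\ell+Q/k)\,|(w,w_t,\varpi)/g|_\rho. \tag{3.7}$$

**Step 4: iteration.** If $D\cdot z=0$, then $km_0\cdot\tilde z=-\partial_\theta^{-1}\operatorname{div}_y\tilde z$. The only term of $\mathcal B$ that retains a factor $k$ is thus $k(m_0\cdot\bar z)F^TF\partial_\theta\tilde z'$, which has mean zero. Since $g\le P$, $\bar g\le1$ and $g^2\le P^2\bar g$, we obtain
$$\langle\!\langle\mathcal B(z,z')\rangle\!\rangle_{\rho'}\le Qk^{1/2}\langle\!\langle z\rangle\!\rangle_\rho\langle\!\langle z'\rangle\!\rangle_\rho. \tag{3.8}$$

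Let $\mathcal K_j$ be the Fejér kernel with mean $1$ and maximum $\mathcal K_j(0)=j$, where $j=\lceil1/\ell\rceil$. Let $\phi$ be the mean-zero primitive of $(\mathcal K_j-1)/(j-1)$. Then
$$\phi'(0)=1,\qquad -2\ell\le\phi'\le1,\qquad |\phi|_\ell\le C\ell.$$
The last bound uses Bernstein's inequality. Fix a Gevrey-$3/2$ cutoff $0\le\chi\le1$, supported in the unit ball and equal to $1$ near $0$.

Start with (3.6) applied to
$$(w^0,\varpi^0)=k^{-1}\chi(y/\ell)\,\phi(\theta)\,(w_*,\varpi_*).$$
By (3.7), (3.8) and the hypothesis on $r$, the residual satisfies $\langle\!\langle R\rangle\!\rangle\le P^C\ell^2/k$.

Now repeatedly add the solutions from Steps 2 and 3 with source $-R$. Reduce the radius by the factor $(1-1/S)^2$ each time. As long as $\langle\!\langle z\rangle\!\rangle\le1/k$, each step multiplies the norm of the residual by at most
$$P^C\ell+Qk^{-1/2}\le e^{-1}.$$
The increments form a geometric series, so the bound on $z$ persists. After $S$ steps, at radius $\ell/10$,
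$$\langle\!\langle R\rangle\!\rangle\le e^{-S}/k,\qquad \langle\!\langle z-w^0\rangle\!\rangle+\langle\!\langle\varpi-\varpi^0\rangle\!\rangle+\langle\!\langle\nabla\bar q\rangle\!\rangle\le P^C\ell^2/k. \tag{3.9}$$

**Step 5: conclusions.** In the old labels,
$$\nabla u^{\rm new}-\nabla u=D(Fz)F^{-1},\qquad H^{\rm new}-H=D\big(F^{-T}(Dq-R)+r\big)F^{-1}.$$
By (3.9), all terms are $O(P^C\ell)$ except those in which $k\partial_\theta$ falls on $w^0$ or on $m_0\varpi^0$. These give the first two lines of (3.1), with $\Phi\circ X=\chi(y/\ell)\phi'(km_0\cdot y)$. Evaluating at $t=0$ gives (3.2).

The field $(z,km_0\cdot z)$ on $\mathbb R^3\times\mathbb T$ has $|\cdot|_{\ell/20}\le k^{-1/3}$. Its flow satisfies (G4) and preserves the graph $\theta=km_0\cdot y$. On this graph it induces a volume-preserving map $Y$ with $X^{\rm new}=X\circ Y$ and $[Y]_{k^{-4}}\le k^{-2}$. By (G3), the size and residual bounds follow.

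This flow moves the point $(y,\theta)=(0,0)$ by at most $k^{-1/4}$. Since $\chi(0)\phi'(0)=1$, the last line of (3.1) follows. ∎

## 4. The weak beam

Fix $N\ge20C_0+400$. Let $\omega$ be sufficiently small depending on $N$, and put
$$\delta=\omega^N,\qquad T=\frac1{\omega\delta}.$$
A quantity is *negligible* if it is $O(\exp(-\omega^{-1/3}))$. All negligible errors below are in fact bounded by a power of $1/\omega$ times $e^{-c/\sqrt\omega}$, so they remain negligible after multiplication by such powers.

**Lemma 4.1.** There is a flow on $[0,T]$ with $\|X_t\|_{1/4}\le1$, $\|r\|_{1/4}\le\exp(-\omega^{-10})$ and
$$\|u(0)\|_{H^s}\le C_s\delta^{1/2}\omega^{-151}.$$
It has $\sigma\le\delta(\frac12+O(\omega))$ and $H=O(\delta)$, and $H-H^T$ is negligible. Its central gradient $M_0$ satisfies $|M_0'|+|M_0''|\le C\delta$ and
$$M_0=\delta\big[(\cos4\omega t\;e_2+\sin4\omega t\;e_3)\otimes e_1+O(\omega)\big].$$
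For some constant matrices $A,B=O(1)$,
$$F(t,0)=I+G(t)-G(0)+O(\omega\delta),\qquad G=\frac\delta\omega(A\cos4\omega t+B\sin4\omega t). \tag{4.1}$$

*Proof.* Put $R=\omega^{-100}$, $\nu(\xi)=-\xi_3/|\xi|$ and $\xi_0=(\sqrt{1-16\omega^2},0,-4\omega)$. The set
$$\Sigma=\{|\xi-\xi_0|\le1/R,\ \ |\nu(\xi)-4\omega|\le1/(RT)\}$$
has measure comparable to $R^{-3}T^{-1}$. With $\tau,\tau^\perp$ associated to $\xi/|\xi|$, define
$$u_1=\frac\delta{|\Sigma|}\int_\Sigma\big[\tau\sin(\xi\cdot x+\nu t)-\tau^\perp\cos(\xi\cdot x+\nu t)\big]\,d\xi.$$
This solves the linear equation, and $\|u_1\|_{H^s}\le C_s\delta|\Sigma|^{-1/2}$.

For $2\le j\le S:=\lfloor\omega^{-10}\rfloor$, solve
$$\partial_tu_j+\mathbb PJu_j=-\sum_{i=1}^{j-1}\mathbb P(u_i\cdot\nabla u_{j-i}),\qquad u_j(0)=0.$$
The spectrum of $u_j$ lies within distance $j/R$ of $\{l\xi_0:l\in\mathbb Z,\ |l|\le j\}$. The linear group preserves $|\hat u(\xi)|$. We use the norm
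$$|u|_\star=\sup_t\big(\|\hat u\|_{L^1(|\xi|\ge1/2)}+R^{1/2}\|\hat u\|_{L^1(|\xi|<1/2)}\big).$$

For $i,j\le S$ we claim that
$$|\mathbb P(u_i\cdot\nabla u_j)|_\star\le CS^2R^{-1/2}|u_i|_\star|u_j|_\star. \tag{4.2}$$
If the first frequency is near a nonzero multiple of $\xi_0$, incompressibility bounds the symbol by $CS^2/R$. The same bound holds if both frequencies are near $0$. In the remaining case the symbol is $O(S)$, and only the first input carries the weight $R^{1/2}$. This proves (4.2). Note that $TS^2R^{-1/2}\le\omega^{29}/\delta$.

We estimate $u_2$ more precisely. A pair $\xi,\xi'\in\Sigma$ interacts with a coefficient $O(1/R)$.

- At the frequency $\xi+\xi'$, the forcing has time frequency about $8\omega$, while the free frequencies are about $\pm4\omega$. The Duhamel integral is $O(1/\omega)$.
- At the frequency $\xi-\xi'$, the forcing has time frequency $O(1/(RT))$. The Duhamel integral is at most $C\min\{T,(R|\xi_3-\xi_3'|)^{-1}\}$. The distribution of $\xi_3=-\nu|\xi|$ on $\Sigma$ has density $O(R/\omega)$, so the average of this bound is $O(\omega^{-1}\log T)$.

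Hence $|u_2|_\star\le C\delta^2R^{-1/2}\omega^{-1}\log T\le\delta^2\omega^{40}$. Induction with (4.2) gives
$$|u_j|_\star\le\delta^2\omega^{20j}\qquad(2\le j\le S).$$
Inequality (4.2) also holds with $L^2$ in place of $L^1$ for the output and for either one input. The same induction then bounds the $L^2$ version of $|u_j|_\star$ by $C\omega^{20(j-1)}\|u_1\|_2$.

Take $u=\sum_{j\le S}u_j$. With the natural pressure, its Eulerian residual is the sum of the terms $\mathbb P(u_i\cdot\nabla u_j)$ with $i+j>S$. This sum has $\|\cdot\|_1\le\omega^S$.

Let $U$ be the time primitive of $u_1$, obtained by integrating each sine and cosine. Then $|U|_1\le C\delta/\omega$. Incompressibility gives $|u_1\cdot\nabla U|_1\le C\delta^2/(\omega R)$. We have
$$X-y=U(t,X)-U(0,y)+\int_0^tE\circ X,\qquad E=u-u_1-u\cdot\nabla U,$$
and $T|E|_1\le C\delta\omega^{39}$. The argument for (G4) gives $[X]_{1/4}\le1$. By (G3), this proves the bounds on $X_t$ and $r$.

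The identity also gives $X(t,0)=O(\delta/\omega)$, and differentiating it gives (4.1). The remaining claims follow from the formula for $u_1$ and the equations for the $u_j$. ∎

## 5. From the beam to a strong shear with almost no twist

We first construct three waves at the level of ODEs. Wave $j$ has background $M_{j-1}$, and $M_j=M_{j-1}+v_j\otimes m_j$. In this section
$$K=\omega^{-20},\qquad \mathfrak h=K^{C_0},\qquad t_\sharp=\mathfrak h^{-3/10}.$$

### 5.1 The first two waves

**Wave 1.** Apply Lemma 2.2 to $M_0$, with $h=\delta$, $\varphi=4\omega t$ and $\nu=2\omega$. By (4.1), the covector $m_1=F(t,0)^{-T}(I-G(0))^Tn_*$ has the required form.

Normalize $h_1(T)=\omega^5/2$. Choose $t_I$ with $h_1(t_I)=\omega^{10}$, and put $\mathcal I=[t_I,T]$. By (2.2),
$$\tfrac12\omega^{10}\le h_1\le\omega^5\ \text{ on }\mathcal I,\qquad \int_0^{t_I}h_1\le\frac{C\omega^{10}}\delta,\qquad \frac{c\,\omega^5}\delta\le\int_{\mathcal I}h_1\le\frac{C\omega^5}\delta. \tag{5.1}$$

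**Wave 2.** Rotate the horizontal axes so that $e_1$ is the horizontal direction of the vector $n_*$ just used. On $\mathcal I$, the background $M_1$ satisfies the hypotheses of Lemma 2.2 with $h=h_1$, $\varphi=\psi_1$ and $\nu=\omega$.

We check the hypothesis on the covector. By (W2), $\zeta_1=-2\omega+O(\delta/\omega)$ is constant up to a negligible error. By (W3), the covectors transported by $M_1$ are therefore, up to negligible errors,
$$p+\zeta_1^{-1}\big(v_1\cdot(m_1\times p)\big)m_1,$$
where $p$ is transported by $M_0$. Each such $p$ is constant up to a relative error $O(\delta/\omega)$. Taking $p(t_I)$ equal to the new $n_*$ gives $m_2$ of the required form. The same formula shows that the fundamental matrix of $M_1$ on $\mathcal I$ is $I+O(\omega^4)$.

Lemma 2.2 gives a wave with
$$h_2(s)\le2\exp\Big(-0.31\int_s^th_1\Big)\,h_2(t)\qquad(s\le t). \tag{5.2}$$
Its coupling and twist are
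$$a_2=-\tfrac12\cos\psi_2+O(\omega),\qquad \kappa_2=-\tfrac12n\cdot e_3-e^\perp\cdot M_1e=\tfrac12\omega+O(\omega^4),$$
where $n,e,e^\perp$ now refer to wave 2.

Choose $T_0\in[T-10/\omega,\,T-1]$ with $\varphi(T_0)\in\pi/2+2\pi\mathbb Z$. Choose the sign and size of $v_2$ so that $h_2(T_0)=\mathfrak h$ and
$$a_2=2^{-3/2}+O(\omega)\qquad\text{for }|t-T_0|\le1.$$

We claim that
$$\big(\log(\kappa_2h_2^2)\big)'(T_0)\le-\omega^6. \tag{5.3}$$
At $T_0$, up to relative errors $O(\omega)$,
$$M_1=h_1\,e_3\otimes e_1,\qquad M_1'=-2\omega h_1\,e_2\otimes e_1,\qquad \tau=(-s_0,c_0,0),$$
$$e=-\frac{\tau+e_3}{\sqrt2},\qquad e^\perp=\frac{\tau-e_3}{\sqrt2},\qquad e'=\omega e^\perp,\qquad (e^\perp)'=-\omega e.$$
It follows that
$$e\cdot M_1e=-\tfrac12s_0h_1+O(\omega h_1),\qquad n\cdot M_1n=O(\omega h_1),$$
$$(e^\perp\cdot M_1e)'=\omega h_1s_0(1-c_0)+O(\omega^2h_1).$$
Moreover $(n\cdot e_3)'=-n\cdot M_1e_3+(n\cdot M_1n)\,n\cdot e_3=O(\omega^2h_1)$, because $m_1\cdot e_3=O(\omega)$ and $n\cdot v_1=O(\omega h_1)$. The left side of (5.3) is therefore
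$$h_1s_0(2c_0-1)+O(\omega h_1).$$
Since $c_0<1/2$ and $h_1(T_0)\ge\omega^5/4$, this proves (5.3).

### 5.2 The third wave

In this subsection we translate time so that $T_0=0$, and normalize $|m_2(0)|=1$. We apply the construction of §2.3 to wave 2. It defines $p,d,\lambda$ and $m_3=p+\lambda m_2$ on all of $\mathcal I$. Write $\hat t=\min(|t|,1)$.

**Step 1: the size of $\lambda$.** For $t\le0$ in $\mathcal I$,
$$K^{-C}\mathfrak h\,\hat t^{\,2}\le\lambda\le K^C\mathfrak h\,\hat t^{\,2},\qquad |\lambda'|\le K^C\mathfrak h\,\hat t. \tag{5.4}$$
For $|t|\le K^{-C}$ this is Taylor's formula. In general, (W1)–(W3) show that $\lambda=(\mathfrak h-v_2\cdot d)/|\zeta_2(0)|$ up to a negligible error, where $\zeta_2=-\omega+O(\omega^4)$. The upper bounds follow.

The angle from $d$ to $v_2$ increases at rate $\omega+O(\omega^4)$. By (W3), the critical points of $v_2\cdot d$ are exactly the times at which these vectors are parallel. Time $0$ is a local maximum.

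Between consecutive local maxima, $\varphi$ increases by $4\pi+O(\omega)$, and $h_1$ is constant up to a factor $1+O(\omega)$. Since $d=d(0)+O(\omega^4)$, Lemma 2.2 gives
$$(\log(|v_2||d|))'=h_1\big(\gamma+\tilde Q(\varphi)+O(\omega)\big),$$
with $\tilde Q$ a trigonometric polynomial of mean zero. Each maximum therefore exceeds the preceding one by a factor at least $1+\omega^{10}$. Before the first maximum, $|v_2|$ is negligible by (5.1) and (5.2). Monotonicity between critical points now gives the lower bound in (5.4).

**Step 2: wave 3 follows wave 2 until time $-t_\sharp$.** Work in the inertial frame, and write $M$ for the background of wave 2 there. Let $\Pi$ be the orthogonal projection onto $m_2^\perp$, and write
$$m_3=\Lambda m_2+q,\qquad q=\Pi p.$$
Then $\Lambda=\lambda+O(1)$ and $\Lambda'=-q\cdot v_2+O(1)$. For $t\le-t_\sharp$, (5.4) gives $\Lambda\gg1$ and $|q\cdot v_2|\le\Lambda^2$.

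Put $w=\Lambda\Pi v_3$, and specify wave 3 by $w=v_2$ at the left endpoint of $\mathcal I$. We have $m_2\cdot v_3=-q\cdot w/\Lambda^2$, and hence $\varpi_3=O_*(|v_3|/\Lambda)$. Equation (2.1) becomes
$$\Pi w'=-\Pi Mw+\frac{(q\cdot w)v_2-(q\cdot v_2)w}\Lambda+O_*\Big(\frac{|w|}\Lambda\Big).$$

Write $w=\alpha(v_2+\beta\,n\times v_2)$. We compute the component along $v_2$ and differentiate the Wronskian $m_2\cdot(v_2\times w)$. As long as $|\beta|\le\mathfrak h^{-1/2}$, this gives
$$\frac{\alpha'}\alpha=O_*\Big(\frac{1+\mathfrak h|\beta|}\Lambda\Big),\qquad \Big(\frac{\beta\,|m_2||v_2|^2}\Lambda\Big)'=O_*\Big(\frac{|v_2|^2}{\Lambda^2}\Big).$$
Integrate the second equation using (5.1), (5.2) and (5.4). We obtain
$$\beta=O_*(\mathfrak h^{-1}\hat t^{\,-1}),\qquad \alpha'/\alpha=O_*(\mathfrak h^{-1}\hat t^{\,-3}).$$
Thus $\beta=O_*(\mathfrak h^{-7/10})$, which closes the bootstrap.

Over any $[s,t]$ in this range, $\log\alpha$ changes by $O_*(\mathfrak h^{-1}(t-s)+\mathfrak h^{-2/5})$. Since $h_3$ is comparable to $\alpha h_2$,
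$$h_3(s)\le C\exp\Big(-0.3\int_s^th_1\Big)\,h_3(t)\qquad(s\le t\le-t_\sharp). \tag{5.5}$$

**Step 3: the twist changes sign.** At $t=-t_\sharp$, the direction of $v_2$ is $\hat d+2\kappa_2(0)\,t\;n\times\hat d+O_*(t^2)$. By Step 2, wave 3 has $V>0$ and $\rho=(2+o(1))\kappa_2(0)\,t$. Hence
$$Z(-t_\sharp)=(1+o(1))\,\kappa_2(0)\,a_2(0)^{-1/2}\,\mathfrak h^{1/5}\in[2,\mathfrak h^{1/5}].$$
So Lemma 2.3(B) applies. At the positive time where $L=K$, we have $\kappa_3\ge1/(8K)$. By part (3) of the lemma and (5.3), $\kappa_3(t_\sharp)<0$.

Put $x=\delta^{-20}$. Between these two times there is a time $t_3$ at which
$$\kappa_3(t_3)=\frac1{2x},\qquad a_3(t_3)=2^{-3/2}+O(\omega).$$
Multiply $v_3$ by a positive constant so that $h_3(t_3)=x^{3C_0^2}$. Put $T_3=t_3+x^{-3C_0}$. On $[t_3,T_3]$ the strength changes by a factor at most $2$.

By (2.3), $h_3$ is negligible until the positive time where $L=1$. After that time $a_3\ge1/10$. By Lemma 2.3(1), estimate (5.5) extends up to $T_3$, with $C$ replaced by a power of $1/\omega$.

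### 5.3 Inserting the three waves

Return to the original time variable. Restrict the beam to $[0,T_3]$, and apply Proposition 3.1(F) three times, with the following parameters.

| wave | $\log P$ | $\log(1/\ell)$ | $\log k$ | lower bound for $-\log h_j(0)$ |
|---|---|---|---|---|
| 1 | $\omega^{-1/4}$ | $\omega^{-1/2}$ | $\omega^{-3/4}$ | $c/\omega$ |
| 2 | $\omega^{9}/\delta$ | $\omega^{8.5}/\delta$ | $\omega^{8}/\delta$ | $c\,\omega^5/\delta$ |
| 3 | $\omega^{7}/\delta$ | $\omega^{6.5}/\delta$ | $\omega^{6}/\delta$ | $c\,\omega^5/\delta$ |

For wave 1, the hypotheses and the last column follow from Lemma 4.1, (2.2) and $2\gamma>1/2$.

For $j=2,3$, the true central gradient before the insertion equals $M_{j-1}$ on $[t_I,T_3]$, up to a negligible error. Lemma 2.1(2) replaces wave $j$ by a wave for the true gradient, with negligible relative error. Extend this wave backward to time zero.

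By (3.1), $\sigma\le h_1/2+2\delta$ after the first insertion, and $\sigma\le(h_1+h_2)/2+3\delta$ after the second. By (5.1) and (5.2), the three quantities
$$\delta T,\qquad \int_0^{t_I}\sigma,\qquad \int_0^{T_3}h_2$$
are $O(\omega^{10}/\delta)$, which is much less than $\log P$. Also $|(\log h_j)'|\le2\sigma$.

Now (5.2), (5.5) and $0.6>1/2$ give $h_j^2\le P\bar g$. They also show that the wave is $P$-increasing, and they give the last column of the table. The size of each flow is at most the next $P$. The residual hypothesis holds because the inherited residual is at most $e^{-x}$, while $k^{-3}\bar g(0)\ge e^{-1/\delta}$.

By (3.2) and the table, the three insertions change the initial datum by at most $C_{s,N}\delta$ in $H^s$.

Finally consider $H$ on $[T_0,T_3]$. The beam and wave 1 contribute $O(\omega^5)$. Wave 2 has positive coupling. Wave 3 is either negligible or has positive coupling. By (3.1), the resulting flow satisfies
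$$H\le\tfrac12\ \text{ on }[T_0,T_3]\times\mathbb R^3,\qquad \int_0^{T_0}\sigma\le1/\delta. \tag{5.6}$$

## 6. The cascade and the proofs of the main results

Keep $T_0$ fixed. For large $x$ put $K=x^{3C_0}$ and $h=K^{C_0}$. Consider a flow on $[0,t_*+1/K]$, where $T_0<t_*$ and $t_*+1/K\le T_0+1$. We say that it has property $\mathcal S(x)$ if the following hold.

1. It has size at most $P=\exp(x^{0.1})$. Also $\|r\|_{1/P}\le e^{-x}$ and $\int_0^{T_0}\sigma\le x^{0.1}$.
2. For $t\ge T_0$, we have $H\le1-1/x$ and $|H|\le h^2$ everywhere.
3. For $t\ge t_*$, its central gradient is within $\exp(-\log^2x)$ of $M+v\otimes m$. Here $|M|+|M'|\le K$, and $(m,v)$ is a wave for $M$. At $t_*$ this wave has strength $h$, and
$$\frac14+\frac1x\le a\le\frac12-\frac1x,\qquad \frac1{10x}\le\kappa\le\frac1x.$$

The flow of §5 has property $\mathcal S(\delta^{-20})$, with $t_*=t_3$, background $M_2$ and wave 3. This follows from the table, (3.1) and (5.6).

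**Lemma 6.1.** For large $x$, a flow with property $\mathcal S(x)$ can be replaced by a flow with property $\mathcal S(x^{3C_0})$ on a shorter interval. The initial datum changes by at most $C_s/x$ in $H^s$, for every $s$.

*Proof.* Apply Lemma 2.3(A) at time $t_*$. Let $t_*^+>t_*$ be the time at which $L=K$. Restrict the flow to $[0,t_*^++h^{-3}]$. This is possible because $t_*^++h^{-3}\le t_*+2t_\sharp\le t_*+1/K$.

By Lemma 2.1(2), the wave given by Lemma 2.3 can be replaced by a wave for the true central gradient. The relative error is at most $x^C\exp(-\log^2x)$. Normalize the new wave to have strength $h^{3C_0}$ at $t_*^+$. It has these properties.

- It is $C$-increasing, and its strength is at most $Ch^{3C_0}$.
- While $L\le1$, its strength is at most $x^Ce^{-c\sqrt x}$. Afterwards its coupling is positive.
- At $t_*^+$, its coupling is $a+O(1/K)$ and its twist lies in $[1/(10K),1/K]$.

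Apply Proposition 3.1(W) with
$$P=\exp(x^{0.1}),\qquad \ell=\exp(-x^{0.2}),\qquad k=\exp(x^{0.3}).$$

We verify $\mathcal S(K)$. Condition 1 follows from the size and residual bounds in the proposition, and from (3.1).

By (3.1), the upper bound on $H$ increases by $O(\ell^{1/2})\le1/x-1/K$. The bound on $|H|$ increases by $O(h^{3C_0+1})$, which is much less than $h^{6C_0}$. This gives condition 2.

In condition 3, take the old central gradient as the background. It is $O(h)$. Its derivative is $O(h^2)$, by the definition of $H$ and the old condition 2. Their sum is less than $K^{3C_0}=h^3$. The new error is $O(\ell^{1/2})$.

Finally, (3.2) bounds the change of the datum by
$$C_s\big(e^{sx^{0.2}-x^{0.3}}+x^Ce^{2sx^{0.3}-c\sqrt x}\big)\le C_s'/x.\qquad∎$$

**Proof of Theorem 1.** Iterating Lemma 6.1 gives flows $u^j$ with property $\mathcal S(x_j)$, where $x_0=\delta^{-20}$ and $x_{j+1}=x_j^{3C_0}$. They are defined on subintervals of $[0,T]$, and $\sup|\nabla u^j|\to\infty$. Their initial data converge in every $H^s$ to a divergence-free $u_0$ with
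$$\|u_0\|_{H^s}\le C_{s,N}\,\varepsilon,\qquad \varepsilon:=\delta^{1/2}\omega^{-151}.$$

Suppose $T_*(u_0,1)>T$. By continuous dependence, for large $j$ the exact solutions $U^j$ with data $u^j(0)$ exist on $[0,T]$ and are uniformly bounded in $H^4$.

The $L^2$ energy estimate for $u^j-U^j$ involves only $\|\nabla U^j\|_\infty$ and the residual of $u^j$. Thus
$$\|u^j-U^j\|_2\le C'e^{-x_j},$$
with $C'$ independent of $j$. The size bound gives $\|u^j\|_{H^4}\le\exp(Cx_j^{0.1})$. By interpolation,
$$\|\nabla(u^j-U^j)\|_\infty\le C\|u^j-U^j\|_2^{3/8}\,\|u^j-U^j\|_{H^4}^{5/8}\longrightarrow0,$$
uniformly in time. This contradicts $\sup|\nabla u^j|\to\infty$.

Therefore $T_*(u_0,1)\le T=\varepsilon^{-2}\omega^{-303}$. Since $\varepsilon=\omega^{N/2-151}$, it suffices to choose $N$ with $\eta(N/2-151)\ge303$. As $\omega$ varies, $\varepsilon$ takes every sufficiently small value. ∎

**Proof of Corollary 2.** If $u$ solves (1.1) with rotation $1$, then $\Omega u(\Omega t,x)$ solves it with rotation $\Omega>0$. A horizontal reflection changes the sign of $\Omega$.

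Theorem 1 therefore gives $\mathcal T(\Omega)<\infty$ for every $\Omega\ne0$. Taking $\varepsilon$ to be a small multiple of $1/|\Omega|$ gives $\mathcal T(\Omega)\le C_{\mathcal X,\eta}|\Omega|^{1+\eta}$ for large $|\Omega|$.

The lower bound is the known Strichartz argument. Take rotation $1$ and $\|u_0\|_{B^{7/2}_{2,1}}\le\varepsilon$. For $2<r<\infty$, the Strichartz estimates of [11] give
$$\|u\|_{L^r(0,t;B^1_{\infty,1})}\le C_r\Big(\|u_0\|_{B^{5/2}_{2,1}}+\int_0^t\|u\cdot\nabla u\|_{B^{5/2}_{2,1}}\Big);$$
see [2, §4.3]. Put $\mathcal U(t)=\int_0^t\|u\|_{W^{1,\infty}}$. The standard energy and product estimates are
$$\|u\|_{B^{7/2}_{2,1}}\le C\varepsilon e^{C\mathcal U},\qquad \|u\cdot\nabla u\|_{B^{5/2}_{2,1}}\le C\|u\|_\infty\|u\|_{B^{7/2}_{2,1}}.$$
Hence $\mathcal U\le C_r\,t^{1-1/r}\varepsilon\,(1+\mathcal Ue^{C\mathcal U})$. By continuity, $\mathcal U\le1$ and the solution exists for $t\le c_r\varepsilon^{-r/(r-1)}$.

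Since $\mathcal X\subset B^{7/2}_{2,1}$, rescaling gives $\mathcal T(\Omega)\ge c_{\mathcal X,r}|\Omega|^{1/(r-1)}$. Let $r\downarrow2$. ∎

## References

1. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.
2. V. Angulo-Castillo, L. C. F. Ferreira, *On the 3D Euler equations with Coriolis force in borderline Besov spaces*, arXiv:1706.07985.
3. G. Bordes, F. Moisy, T. Dauxois, P.-P. Cortet, *Experimental evidence of a triadic resonance of plane inertial waves in a rotating fluid*, arXiv:1112.4053.
4. Y. Brenier, *The least action principle and the related concept of generalized flows for incompressible perfect fluids*, J. Amer. Math. Soc. 2 (1989).
5. C. Cheverry, *Cascade of phases in turbulent flows*, Bull. Soc. Math. France 134 (2006).
6. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force*, arXiv:2309.08495.
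7. A. D. D. Craik, W. O. Criminale, *Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier–Stokes equations*, Proc. Roy. Soc. London A 406 (1986).
8. A. Dutrifoy, *Examples of dispersive effects in non-viscous rotating fluids*, J. Math. Pures Appl. 84 (2005).
9. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
10. Y. Guo, B. Pausader, K. Widmayer, *Global axisymmetric Euler flows with rotation*, Invent. Math. 231 (2023).
11. Y. Koh, S. Lee, R. Takada, *Strichartz estimates for the Euler equations in the rotational framework*, J. Differential Equations 256 (2014).
12. D. O. Mora et al., *Three-dimensionality of the triadic resonance instability of a plane inertial wave*, arXiv:2107.07937.
13. OpenAI, *Finite time blowup for the Euler equation*, preprint, 2026.
14. X. Ren, G. Tian, *Global solutions to the Euler–Coriolis system*, arXiv:2405.18390.
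15. F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.
16. R. Takada, *Long time existence of classical solutions for the 3D incompressible rotating Euler equations*, J. Math. Soc. Japan 68 (2016), 579–608.
17. F. Zheng, *Finite-time blowup of the Euler equation without forcing*, arXiv:2610.02509.
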